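\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Diff}{\mathscr{D}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title{Minimal flows on Euclidean spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq 3$, we construct a flow on $\R^n$ all of whose orbits are dense.  It is generated by the restriction of an entire vector field on $\C^n$.  We also obtain a smooth flow on the sphere $S^n$, and in particular on $S^3$, with one rest point and all other orbits dense.  The proof shares with holomorphic dynamics the technique of redirecting orbits outside a large compact set.  In dimension three, we apply it to a horocycle flow that has been cut and reglued along an annulus.
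\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}
\label{sec:intro}

\noindent
A flow, or the complete vector field that generates it, is \emph{minimal} if each of its orbits is dense.  Orbits are taken in both directions of time.  Deciding which manifolds carry minimal flows is a classical problem, and Gottschalk's question about $S^3$ is its best-known case \cite{Gottschalk1958}.  This paper solves the problem for Euclidean spaces.  The corresponding question for a single homeomorphism goes back to Ulam \cite[Problem 115]{Scottish}.

Flows on $\R^n$, $n\geq 3$, with \emph{some} dense orbit have long been known \cite{Sidorov1968}.  The difficulty is to leave no exceptional orbit.  In the plane this is impossible, for flows by the Poincar\'e--Bendixson theorem, and for homeomorphisms even after finitely many points are removed \cite{LY1997}.  It is also impossible for orientation-reversing homeomorphisms of $\R^3$ \cite{HLR2013}.  The standard sources of minimal flows are homogeneous spaces \cite{Hedlund1936}, closed manifolds with a locally free action of a $2$-torus \cite{FH1977}, and non-compact surfaces of positive genus (see \cite{EPS2017} and the references there).  We know of no published minimal flow on $\R^n$ for any $n\geq 3$.

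Our main results are as follows.

\begin{theorem}  \label{t:main}
Let $n\geq 3$.
\begin{enumerate}
\item[(a)]  There is an entire vector field on $\C^n$ whose restriction to $\R^n$ is real, bounded, and minimal.  In particular, $\R^n$ carries a minimal real-analytic flow.
\item[(b)]  Every nonempty finite subset $E$ of $S^n$ is the zero set of a smooth vector field on $S^n$ all of whose orbits outside $E$ are dense.
\end{enumerate}
\end{theorem}

The idea of making changes near infinity comes from Arosio and L\'arusson's work on generic automorphisms of Stein manifolds \cite[proof of Theorem 4]{AL}, which in turn builds on \cite{FS1997} and \cite{PVW2008}.  They follow an orbit until it leaves a given compact set, and there they move it along a path onto a stable manifold, where its future is known.  Holomorphic approximation makes the change global and almost invisible on the compact set.  The connection obtained is stable, so countably many connections can be made to coexist.

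Our construction has two main parts.  First, we take a horocycle flow as a model.  Theorem \ref{t:euclidean} shows that this flow, multiplied by a linear flow on a torus if $n>3$, can be cut and reglued so that the underlying manifold becomes $\R^n$.  Second, we have to redirect all orbits through a compact set at once.  This is Proposition \ref{p:step}, where the available returns to a region near infinity are used to make the reglued part so thin that orbits seldom meet it.

\begin{remark}  \label{r:main}
(1)  Translation is minimal on $\R$.  Thus $\R^n$ carries a minimal flow if and only if $n\neq 2$.

(2)  One cannot ask for all \emph{forward} orbits to be dense.  If they were, the points of a closed ball would return to its interior within a bounded time, and the forward orbit of the ball would be compact.

(3)  Several other ideas used here are not ours.  Cutting a unit tangent bundle above a closed geodesic and regluing it is due to Handel and Thurston \cite{HT1980}, who produced Anosov flows on closed manifolds.  Obtaining a system as a limit of conjugates of simple models is the method of Anosov and Katok \cite{AK1970}.  The induction in Section \ref{sec:entire} follows the usual pattern of Carleman approximation; see \cite{DHKW2026} for a recent version for diffeomorphisms.  Approximation alone is not enough here, since we need to retain minimality.
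\end{remark}

The following conventions are used throughout.
\begin{itemize}
\item  Smooth means $C^\infty$.  An \emph{orbit} of a vector field, complete or not, is a maximal integral curve.
\item  A diffeomorphism between manifolds with nowhere vanishing vector fields is \emph{foliated} on a set if, on that set, it takes the first field to a positive multiple of the second.
\item  $\Diff(W)$ is the group of diffeomorphisms of a manifold $W$ that are joined to the identity by a compactly supported isotopy.  If $W$ is open in a larger manifold, they are extended by the identity.  The \emph{fragmentation lemma} says that for every open cover $(W_i)$ of $W$, the groups $\Diff(W_i)$ generate $\Diff(W)$ \cite[Lemma 2.1.8]{Banyaga1997}.
\item  $\T^k=(\R/2\pi\Z)^k$.  In particular, $\T^0$ is a point.
\end{itemize}

\section{Preliminaries on the horocycle flow}
\label{sec:horocycle}

\noindent
Let $O$ be a compact hyperbolic disc with geodesic boundary and two cone points, of orders $2$ and $3$.  Such an orbifold exists because its Euler characteristic is $-1/6$.  The double of $O$ is the quotient of the hyperbolic plane by a cocompact lattice $\Lambda$ in $\mathrm{PSL}_2(\R)$.  Its unit tangent bundle is the closed $3$-manifold $Y_3=\Lambda\backslash \mathrm{PSL}_2(\R)$.  The geodesic flow $a_s$ and the horocycle flow $u_t$ on $Y_3$ satisfy
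\begin{equation}  \label{e:commute}
a_s\circ u_t=u_{te^{-s}}\circ a_s.
\end{equation}
Hedlund's theorem says that the horocycle flow of a cocompact lattice is minimal \cite{Hedlund1936}.

The unit vectors based on $\partial O$ form a torus that divides $Y_3$ into two pieces $X^-$ and $X^+$.  Orient $\partial O$.  Its positive unit tangent vectors form a circle $Z_3$ in this torus, which is a closed orbit of the geodesic flow.  Along $Z_3$, the horocycle flow crosses the torus transversely, say from $X^-$ to $X^+$.  Fix a thin open annulus $\Delta_3$ around $Z_3$ in the torus and write $\Delta_3=Z_3\times\R$, with $Z_3=Z_3\times\{0\}$.  We take it thin enough that $(x,t)\mapsto u_t(x)$ embeds $\overline{\Delta_3}\times[-\epsilon,\epsilon]$ for some $\epsilon>0$.

\begin{lemma}  \label{l:ball}
Attaching a $2$-handle to $X^\pm$ along $Z_3$ produces a $3$-ball.
\end{lemma}

\begin{proof}
Each half of the double of $O$ is diffeomorphic to the modular orbifold with its cusp cut off along a closed horocycle.  The bundle of tangent directions of the modular orbifold is the space of lattices in $\C$ up to positive scaling.  The Weierstrass invariants $(g_2,g_3)$ identify this space with the complement in $S^3$ of the trefoil knot $g_2^3=27g_3^2$ (see \cite[\S 10]{Milnor1971} or \cite{Ghys2007}).  Hence $X^\pm$ is a trefoil exterior.

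Turning vectors through a right angle moves $Z_3$, within $\partial X^\pm$, to the curve of lattices $\Z+\tau\Z$ with $\operatorname{Im}\tau$ a large constant.  This curve bounds a disc, parametrised by $q=e^{2\pi i\tau}$, in the tubular neighbourhood of the knot.  The disc meets the knot once and transversely, since $g_2^3-27g_3^2$ has a simple zero at $q=0$.  So $Z_3$ is a meridian.  A knot exterior with a $2$-handle attached along a meridian is the complement of an open ball in $S^3$.
\end{proof}

For $n=3+k$, $k\geq 0$, set
\[ Y=Y_3\times\T^k, \qquad Z=Z_3\times\T^k, \qquad \Delta=\Delta_3\times\T^k=Z\times\R. \]
The last coordinate on $Z\times \R$ is called $y$, and $\Delta_r=\{|y|<r\}$.  A subset of $\Delta$ is \emph{bounded} if $y$ is bounded on it.  A \emph{fibre} is a set $\{x\}\times\T^k$ with $x\in Y_3$, and a union of fibres is called \emph{fibred}.  Given $\nu\in\R^k$, define a flow on $Y$ by $\phi_t(x,\vartheta)=(u_t(x),\vartheta+t\nu)$.  We call the compact set
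\[ N(r,T)=\{\phi_t(x): x\in\overline{\Delta_r},\ |t|\leq T\} \]
a \emph{tube}, and say that it is \emph{embedded} if $(x,t)\mapsto\phi_t(x)$ is an embedding of $\overline{\Delta_r}\times[-T,T]$.

\begin{lemma}  \label{l:model}
\begin{enumerate}
\item[(a)]  There is $\nu$ for which $\phi$ is minimal.
\item[(b)]  Given $T>0$ and a nonempty open set $U\subset Y$, for all small $r>0$ the tube $N(r,T)$ is embedded and does not contain $U$.
\item[(c)]  For every nonempty fibred open set $V\subset Y$, there is a finite open cover $\mathscr A_V$ of $Z$ with the following property.  For each $A\in\mathscr A_V$, each $T>0$, and each choice of sign, there is a smooth function $\tau:\overline A\to(T,\infty)$ such that $\phi_{\pm\tau(z)}(z)\in V$ for all $z\in\overline A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a)  Call $\alpha\in\R$ an eigenvalue if $f\circ u_t=e^{i\alpha t}f$ for all $t$ and some continuous $f:Y_3\to S^1$.  Such functions with different eigenvalues are at distance $2$ in the separable space $C(Y_3)$, so there are only countably many eigenvalues.  Choose $\nu$ so that $\langle p,\nu\rangle$ is not an eigenvalue for any $p\in\Z^k\setminus\{0\}$.  A minimal set $X$ of $\phi$ projects onto $Y_3$.  Translations of $\T^k$ permute the minimal sets, so $X$ meets each fibre in a coset of its stabiliser, a closed subgroup of $\T^k$.  If this subgroup were proper, some character $e^{i\langle p,\vartheta\rangle}$, $p\neq 0$, would descend from $X$ to $Y_3$, and $\langle p,\nu\rangle$ would be an eigenvalue.  Thus $X=Y$.

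(b)  Suppose that $z$ and $u_t(z)$ both lie in $Z_3$, with $t\neq 0$.  By \eqref{e:commute}, so do $a_s(z)$ and $u_{te^{-s}}(a_s(z))$ for all $s$.  This is impossible once $|t|e^{-s}<\epsilon$.  Hence the local diffeomorphism $(x,t)\mapsto\phi_t(x)$ is injective on the compact set $Z\times[-T,T]$, and therefore on a neighbourhood of it.  As $r\to 0$, the tubes decrease to the image of $Z\times[-T,T]$, which has empty interior.

(c)  Write $V=V_3\times\T^k$.  Choose a nonempty open set $V_3'$ and a small $s_0>0$ such that $a_s(V_3')\subset V_3$ for $|s|\leq s_0$.  Cover $Z$ by finitely many sets $A=\{a_s(z):|s|<s_0\}\times\T^k$, $z\in Z_3$.  As $u$ is minimal and $Y_3$ is compact, for either sign there are arbitrarily large $t$ with $u_{\pm t}(z)\in V_3'$.  By \eqref{e:commute}, we may take $\tau=te^{-s}$.
\end{proof}

From now on, $\nu$ is as in (a).  For each $V$ we fix a cover $\mathscr A_V$ as in (c) and let $l_V$ be the number of its members.

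\section{Regluing}
\label{sec:regluing}

\noindent
A \emph{regluing} is a diffeomorphism $\beta:\Delta\setminus C^-\to\Delta\setminus C^+$, where $C^\pm\subset\Delta$ are compact, which is the identity outside a compact set $S\subset\Delta$ containing $C^-\cup C^+$.  It is \emph{supported in} $\Delta_r$ if we can take $S\subset\Delta_r$.  Let $Y_\beta$ be the manifold obtained from the disjoint union of
\[ Y\setminus S \qquad\textrm{and}\qquad (\Delta\setminus C^-)\times(-\epsilon,\epsilon) \]
by identifying $(x,t)$ with $\phi_t(x)$ if $t<0$ or $x\notin S$, and with $\phi_t(\beta(x))$ if $t>0$.  It is Hausdorff, since the only points added to $Y\setminus S$ are the points $(x,0)$ with $x\in S\setminus C^-$, and for these both $x$ and $\beta(x)$ lie in $S$.  It does not depend on the choice of $S$, nor, as a manifold, on $\nu$.

The generator of $\phi$ and the field $\partial/\partial t$ define a smooth nowhere vanishing vector field on $Y_\beta$, in general incomplete.  An orbit that arrives at $x\in\Delta\setminus C^-$ continues from $\beta(x)$.  An orbit that arrives at $C^-$ ends there.

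The hypersurface $(\Delta\setminus C^-)\times\{0\}$ is the \emph{seam} of $Y_\beta$, and we identify it with $\Delta\setminus C^-$.  A sequence in the seam that approaches $C^-$ in $\Delta$ leaves every compact subset of $Y_\beta$.  Restricting $\beta$ to a smaller domain deletes the corresponding part of the seam from $Y_\beta$.  If $\beta$ is supported in $\Delta_r$, we regard $Y\setminus\overline{\Delta_r}$ as an open subset of $Y_\beta$.

We call $\beta$ \emph{admissible} if the following hold.
\begin{enumerate}
\item[(A1)]  $C^-$ and $C^+$ are nowhere dense in $\Delta$.
\item[(A2)]  Every connected component of $\Delta\setminus C^-$ is unbounded.
\item[(A3)]  For some $z_*\in Z_3$, the fibre over $(z_*,y)\in\Delta_3$ is contained in $C^-$ when $y=0$ and is disjoint from $C^-$ when $y<0$.
\end{enumerate}

\begin{theorem}  \label{t:euclidean}
For every $n\geq 3$, there is an admissible regluing $\beta$ such that $Y_\beta$ is diffeomorphic to $\R^n$.
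\end{theorem}

The proof rests on a local model, in which regluing imitates surgery on a circle.  Let $B$ be the open ball of radius $\delta$ about the origin in $\R^m\times\R$, $m\geq 1$, with last coordinate $t$.  Let $D\subset\C$ be the open disc of radius $\delta$ about $0$.  We use the identification
\begin{equation}  \label{e:polar}
(B\setminus\{0\})\times S^1\cong S^m\times(D\setminus\{0\}), \qquad (\varrho\,\omega,e^{i\vartheta})\mapsto(\omega,\varrho e^{i\vartheta}).
\end{equation}
If a manifold $X$ contains $B\times S^1$ as an open subset, let $\widehat X$ be the result of removing $\{0\}\times S^1$ and filling in $S^m\times\{0\}$.  Let $H^\pm\subset S^m$ be the closed hemispheres $\pm t\geq 0$, and let $S^{m-1}$ be their common boundary.  Choose real numbers $0<c<c'<\delta$ and $b\in\Diff(D)$ with $b(c)=0$.  Define
\[ \gamma(\omega,\zeta)=(\omega,b(\zeta)), \qquad \omega\in S^{m-1},\quad \zeta\in D\setminus\{0,c\}. \]
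We can reglue $X$ by $\gamma$ along the hypersurface $\{t=0\}$ of $B\times S^1$, exactly as above, using any vector field that crosses it in the direction of increasing $t$.

\begin{lemma}  \label{l:surgery}
The reglued manifold is diffeomorphic to
\[ \widehat X\setminus\big((H^-\times\{0\})\cup(H^+\times\{c\})\big), \]
by a diffeomorphism that sends each point $(\omega,\zeta)$ of the seam to $(\omega,\zeta)$.
\end{lemma}

\begin{proof}
Use the identity outside $B\times S^1$ and on the lower half $\omega\in H^-$, and use $\id\times b^{-1}$ on the upper half $\omega\in H^+$.  By the definition of $\gamma$, these maps agree on the seam.  They define a homeomorphism onto the stated set that is a diffeomorphism on each closed side of the seam.  By uniqueness of collars, such a homeomorphism can be changed near the seam, but not on it, into a diffeomorphism \cite[Chapter 8, Theorem 1.9]{Hirsch1976}.
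\end{proof}

\begin{proof}[Proof of Theorem \ref{t:euclidean}]
We prove a little more by induction on $n$, namely that the seam contains a bounded set $\rho\subset\{y>0\}$ such that the pair $(Y_\beta,\rho)$ is diffeomorphic to $(\R^n,[0,\infty)e_1)$.

\smallskip\noindent
{\it Step 1.  The case $n=3$.}  We use the local model with $m=1$, $X=Y_3$, $S^1=Z_3$, and the flow box coordinates $(y,t)$ on $B$.  Then $S^0=\{\pm1\}$ records the sign of $y$.  The manifold $\widehat X$ is the union, along their boundaries, of the two pieces $(X^\pm\setminus Z_3)\cup(H^\pm\times D)$.  Each is $X^\pm$ with a $2$-handle attached along $Z_3$.  By Lemma \ref{l:ball}, $\widehat X$ is a union of two $3$-balls, so it is diffeomorphic to $S^3$.

Extend $\gamma$ by the identity, and let $\beta$ be its restriction to the complement of the segment $\{-1\}\times(0,c)$.  Thus $C^-$ consists of the circle $Z_3$, a segment in $\{y\leq 0\}$ running from $Z_3$ in the $y$-direction, and one point in $\{y>0\}$.  Conditions (A1)--(A3) are clear.  By Lemma \ref{l:surgery}, $Y_\beta\cong S^3\setminus\Gamma$, where
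\[ \Gamma=(H^-\times\{0\})\cup(\{-1\}\times[0,c])\cup(H^+\times\{c\}) \]
is an arc from $(1,0)$ to $(1,c)$.  Put $\rho=\{1\}\times(c,c']$.

The arc $\Gamma\cup\rho$ is smooth except for three corners, all in $\Gamma$, and near each corner it consists of two coordinate half-axes.  Coning a diffeomorphism of a small sphere about each corner, we straighten the corners by a homeomorphism of $S^3$ that is a diffeomorphism away from them.  The resulting smooth arc is ambient isotopic to an arc of a great circle.  Its subarc $\Gamma$ can be collapsed to a point by a map that preserves the great circle and is a diffeomorphism off $\Gamma$.  Stereographic projection from that point gives $(Y_\beta,\rho)\cong(\R^3,[0,\infty)e_1)$.

\smallskip\noindent
{\it Step 2.  From $n$ to $n+1$.}  Identify $(Y_\beta,\rho)$ with $(\R^n,[0,\infty)e_1)$ and call the seam $\Sigma$.  We may assume that $\Sigma$ coincides with $\{x_n=0\}$ near $0$ and that the orbits cross it upwards.  Indeed, after an orthogonal map fixing $e_1$, it is locally a graph $x_n=f(x_1,\ldots,x_{n-1})$, with $d_0f=0$ and $f=0$ along $\rho$, and we subtract $f$ from $x_n$ near $0$ using a cutoff.

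Regluing $Y\times S^1$ by $\beta\times\id$ gives $\R^n\times S^1$, with seam $\Sigma\times S^1$.  Apply the local model with $m=n-1$ and $X=\R^n\times S^1$, taking $B$ so small that $B\cap\Sigma$ is flat and is a bounded subset of $\{y>0\}$.  Extend $\gamma$ by the identity, and let $\beta'$ be the restriction of $(\beta\times\id)\circ\gamma$ to the complement in $\Delta\times S^1$ of
\[ \big((C^-\cup\rho)\times S^1\big)\cup\big(S^{m-1}\times\{c\}\big). \]
Since $\rho$ is bounded and closed in $\Sigma$, this set is compact, and so is the complement of the image of $\beta'$.  Both are nowhere dense.  Removing the properly embedded ray $\rho$ disconnects no component of $\Sigma$, and $S^{m-1}\times\{c\}$ has codimension $2$ in $\Sigma\times S^1$, so (A2) persists.  So does (A3), since the new deletions lie in $\{y>0\}$.  Hence $\beta'$ is admissible.

Formula \eqref{e:polar}, applied to all of $\R^n\setminus\{0\}$, identifies $\widehat X$ with $S^m\times\C$.  By Lemma \ref{l:surgery}, $(Y\times S^1)_{\beta'}$ is diffeomorphic to
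\[ \big((S^m\setminus\{e_1\})\times\C\big)\setminus\big((H^-\times\{0\})\cup(H^+\times\{c\})\big). \]
Stereographic projection from the point $e_1\in S^{m-1}$ turns this into
\[ \R^{m-1}\times\Big((\R\times\C)\setminus\big(((-\infty,0]\times\{0\})\cup([0,\infty)\times\{c\})\big)\Big). \]
The second factor is $\R^3$ with two disjoint closed half-lines removed.  It is diffeomorphic to $\R\times\C$ by a map that is the identity unless $\zeta$ is close to $0$ or $c$.  So our manifold is $\R^{m+2}=\R^{n+1}$.  Its seam contains the affine subspace $\R^{m-1}\times\{(0,c')\}$, which has positive dimension and comes from $(B\cap\Sigma)\times S^1$.  Any closed half-line in this subspace serves as the new $\rho$.
\end{proof}

\section{Redirecting orbits}
\label{sec:redirect}

\noindent
This section contains the dynamical part of the argument.

\begin{theorem}  \label{t:smooth}
If $\beta$ is an admissible regluing, then the manifold $Y_\beta$ carries a smooth minimal flow.
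\end{theorem}

For $0<\lambda\leq 1$, let $\kappa_\lambda(z,y)=(z,\lambda y)$ on $\Delta=Z\times\R$.  If $\theta$ is a regluing or a diffeomorphism of $\Delta$, write $\theta_\lambda=\kappa_\lambda\theta\kappa_\lambda^{-1}$.  If $\beta$ is admissible, so is $\beta_\lambda$.  Also $Y_{\beta_\lambda}\cong Y_\beta$: on any bounded set $\kappa_\lambda$ agrees with an element of $\Diff(\Delta)$, and we can run an isotopy from that element to the identity on each side of the seam.  We need diffeomorphisms of this kind that are foliated outside a prescribed open set.

Let $V\subset Y$ be a nonempty fibred open set.  A diffeomorphism of $\Delta$ is \emph{$(V,r,l)$-short} if it is a product of $l$ factors, each in $\Diff(A\times(-r,r))$ for some $A\in\mathscr A_V$.  The strength of a contraction has no effect on the number of factors it requires.

\begin{lemma}  \label{l:contract}
If $0<r'<r$ and $0<\lambda\leq 1$, then some $(V,r,l_V)$-short diffeomorphism equals $\kappa_\lambda$ on $\Delta_{r'}$.
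\end{lemma}

\begin{proof}
Let $\psi_s$ be the flow of a compactly supported vector field on $(-r,r)$ that equals $-y\,\partial/\partial y$ on $[-r',r']$.  Let $(\chi_A)$ be a partition of unity on $Z$ subordinate to $\mathscr A_V$.  Take the product of the maps $(z,y)\mapsto(z,\psi_{s\chi_A(z)}(y))$, where $s=-\log\lambda$.
\end{proof}

\begin{lemma}  \label{l:transport}
Given $V$, $l\geq 1$, and $T_0>0$, there are $T>T_0$ and $r_0>0$ such that $N(r_0,T)$ is embedded and the following holds.  Let $r\leq r_0$, let $\beta$ be a regluing supported in $\Delta_r$, let $\theta^-$ and $\theta^+$ be $(V,r,l)$-short, and put $\beta'=\theta^+\beta(\theta^-)^{-1}$.  Then there is a diffeomorphism $G:Y_\beta\to Y_{\beta'}$ such that
\begin{enumerate}
\item[(a)]  $G(\phi_t(x))=\phi_t(\theta^\pm(x))$ for $x\in\Delta_r$ and $0<\pm t\leq T_0$,
\item[(b)]  $G$ is the identity on $Y\setminus N(r,T)$,
\item[(c)]  $G$ is foliated outside a compact subset of $V\setminus\overline{\Delta_r}$.
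\end{enumerate}
\end{lemma}

\begin{proof}
Consider a sequence $A_1,\ldots,A_l$ in $\mathscr A_V$.  By Lemma \ref{l:model}(c), there are smooth functions $\tau_i$ on $\overline{A_i}$ with $\phi_{\tau_i(z)}(z)\in V$, such that the intervals $I_i=[\min\tau_i-1,\max\tau_i+1]$ are disjoint, lie in $(T_0,\infty)$, and occur in increasing order.  Take $T$ beyond $I_l$.  Choose $r_0>0$ and $0<\eta<1$ so that $N(r_0,T)$ is embedded and each of the slabs
\[ Q_i=\{\phi_t(z,y): z\in\overline{A_i},\ |y|\leq r_0,\ |t-\tau_i(z)|\leq\eta\} \]
lies in $V$.  There are finitely many sequences, so the same $T$, $r_0$, $\eta$ can be used for all of them, and for negative time as well.

Write $\theta^+=\theta_l\cdots\theta_1$, with $\theta_i\in\Diff(W_i)$ and $W_i=A_i\times(-r,r)$.  We use the coordinates $(x,t)$ on the tube.  Choose a value $t_i$ of $\tau_i$.  Let $P_i$ be a diffeomorphism of $W_i\times[0,T]$ that preserves $x$, is the identity for $t\notin I_i$, and maps $\{|t-t_i|\leq\eta\}$ onto $\{|t-\tau_i|\leq\eta\}$.  Let $\Theta_i(x,t)=(\theta_{i,t}(x),t)$, where $\theta_{i,t}$ is a compactly supported isotopy of $W_i$ that equals $\theta_i$ for $t\leq t_i-\eta$ and the identity for $t\geq t_i+\eta$.

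The map $G_i=P_i\Theta_iP_i^{-1}$ extends by the identity to $\Delta_r\times[0,T]$.  It equals $\theta_i\times\id$ before $I_i$ and the identity after $I_i$, and it is foliated outside $Q_i$.  Since $G_1,\ldots,G_{i-1}$ fix $Q_i$ pointwise, $G_l\cdots G_1$ is foliated outside $Q_1\cup\cdots\cup Q_l$.  It equals $\theta^+\times\id$ for $t\leq T_0$ and the identity near $t=T$.

Define $G$ to be this map for $t>0$, the analogous map made from $\theta^-$ for $t<0$, and the identity outside the tube.  Since $\theta^+\beta=\beta'\theta^-$, in the charts around the two seams we have $G(x,t)=(\theta^-(x),t)$ for small $t$ of either sign.  So $G$ extends across the seam as a diffeomorphism.
\end{proof}

By a \emph{window} we mean a nonempty fibred open set $V\subset Y$ with $\overline V\cap Z=\varnothing$.  It will be the region in which changes are allowed.  For each window $V$, let $T_1$ be the number $T$ that Lemma \ref{l:transport} gives for $(V,l_V,1)$, and let $T_2$ be the one it gives for $(V,l_V,T_1)$.  Fix $r(V)>0$, no larger than either of the corresponding numbers $r_0$, such that
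\[ \overline V\cap\overline{\Delta_{r(V)}}=\varnothing \qquad\textrm{and}\qquad V\not\subset N(r(V),T_2). \]
We call $(\beta,V)$ a \emph{good pair} if $V$ is a window and $\beta$ is an admissible regluing supported in $\Delta_{r(V)}$.

\begin{proposition}  \label{p:step}
Let $(\beta,V)$ be a good pair, let $K\subset Y_\beta$ be compact, and let $U\subset Y_\beta$ be open and nonempty.  Then there are a good pair $(\beta',V')$ and a diffeomorphism $G:Y_\beta\to Y_{\beta'}$ such that
\begin{enumerate}
\item[(a)]  $G$ is foliated outside a compact subset of $V$,
\item[(b)]  every point of $G(K)$ lies on an orbit segment that meets $G(U)$ and is disjoint from $\overline{V'}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $r=r(V)$.  After shrinking $U$, we may assume that it lies in $Y\setminus\overline{\Delta_r}$ and is either disjoint from $N(r,T_1)$ or contained in it.  In the first case, put $T_0=1$ and let $x_0$ be any point of $\Delta_r\setminus C^-$.  In the second case, put $T_0=T_1$.  Then by (A1) there are $x_0\in\Delta_r\setminus C^-$ and $0<t_0<T_1$ such that $U$ contains one of the points $\phi_{-t_0}(x_0)$ and $\phi_{t_0}(\beta(x_0))$.  Call that point $p$.

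\smallskip\noindent
{\it Step 1.  Moving along paths.}  Choose $r_1<r$ so that $\beta$ is supported in $\Delta_{r_1}$.  By (A3), the fibres over $(z_*,y)$ leave every compact subset of $Y_\beta$ as $y$ increases to $0$.  Choose one of them, $F\subset\Delta_r\setminus C^-$, that misses $K$ and $x_0$.

By decreasing $y$, push $F$ to a fibre $F'\subset\Delta_r\setminus\overline{\Delta_{r_1}}$, using a compactly supported isotopy of $\Delta_r\setminus C^-$.  As $F'$ has codimension $2$ in $\Delta$, by (A2) the image of $x_0$ can be joined to $\Delta_r\setminus\overline{\Delta_{r_1}}$ by a path in $\Delta_r\setminus(C^-\cup F')$.  Push it along this path, keeping $F'$ fixed.  We obtain $\theta^-\in\Diff(\Delta_r\setminus C^-)$ with
\[ \theta^-(F)=F', \qquad \theta^-(x_0)\notin\overline{\Delta_{r_1}}. \]
Let $\theta^+=\beta\theta^-\beta^{-1}\in\Diff(\Delta_r\setminus C^+)$.  Then
\begin{equation}  \label{e:unchanged}
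\theta^+\beta(\theta^-)^{-1}=\beta, \qquad \theta^+(\beta(x_0))=\theta^-(x_0).
\end{equation}
Choose $r_2\in(r_1,r)$ so that $\theta^\pm\in\Diff(\Delta_{r_2})$ and $\Delta_{r_2}$ contains $F$, $x_0$, and $\beta(x_0)$.

\smallskip\noindent
{\it Step 2.  Making room for the move.}  The set $W=V\setminus N(r,T_2)$ is nonempty, open, and fibred.  By the fragmentation lemma, $\theta^-$ and $\theta^+$ are $(W,r_2,l)$-short for some $l$.  Hence $\theta_\lambda^\pm$ are $(W,\lambda r_2,l)$-short for every $\lambda$, with the same $l$.  Let $T_3$ and $r_3$ be the numbers given by Lemma \ref{l:transport} for $(W,l+l_W,T_1)$.  Fix $\lambda$ so small that $\lambda r_2\leq r_3$ and $U\not\subset N(\lambda r_2,T_3)$.

By Lemma \ref{l:contract}, some $(V,r,l_V)$-short map equals $\kappa_\lambda$ on $\Delta_{r_2}$.  Apply Lemma \ref{l:transport} for $(V,l_V,T_0)$ with this map on both sides.  We get a diffeomorphism
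\[ G_1:Y_\beta\to Y_{\beta_\lambda} \]
that is foliated outside a compact subset of $V$ and is the identity on $W$.  In the first case it is also the identity on $U$.

\smallskip\noindent
{\it Step 3.  Carrying out the move and contracting again.}  Let $0<\mu\leq 1$; its value will be fixed in Step 4.  By Lemma \ref{l:contract}, there is a $(W,\lambda r_1,l_W)$-short map $\sigma$ with $\sigma\beta_\lambda\sigma^{-1}=\beta_{\lambda\mu}$.  Whatever $\mu$ is, the maps $\sigma\theta_\lambda^\pm$ are $(W,\lambda r_2,l+l_W)$-short.  In view of \eqref{e:unchanged}, Lemma \ref{l:transport} applied to them gives a diffeomorphism
\[ G_2:Y_{\beta_\lambda}\to Y_{\beta_{\lambda\mu}} \]
that is foliated outside a compact subset of $W$ and is the identity outside $N(\lambda r_2,T_3)$.  Put $\beta'=\beta_{\lambda\mu}$ and $G=G_2G_1$.  Then (a) holds.

We claim that there are nonempty open subsets $U^*$ and $V^*$ of $Y\setminus\overline{\Delta_{\lambda r_1}}$, \emph{independent of $\mu$}, such that $V^*$ is fibred and
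\[ U^*\subset G(U), \qquad V^*\cap G(K)=\varnothing. \]
Since $\sigma$ is the identity outside $\Delta_{\lambda r_1}$, we have
\begin{equation}  \label{e:independent}
G(\phi_t(x))=\phi_t(\kappa_\lambda\theta^\pm(x))
\end{equation}
whenever $x\in\Delta_{r_2}$, $\theta^\pm(x)\notin\overline{\Delta_{r_1}}$, and $0<\pm t\leq T_0$.  The right side does not involve $\mu$.  For small $t<0$, the fibre $\phi_t(F)$ misses $K$, formula \eqref{e:independent} holds near it, and its image is the fibre $\phi_t(\kappa_\lambda(F'))$.  A small fibred neighbourhood of that image serves as $V^*$.  In the first case, take $U^*=U\setminus N(\lambda r_2,T_3)$.  In the second case, \eqref{e:independent} holds near $p$ by Step 1, and we let $U^*$ be the image of a small neighbourhood of $p$.  This proves the claim.

\smallskip\noindent
{\it Step 4.  The new window.}  As $\phi$ is minimal and $Y$ is compact, there is $R>0$ such that every $\phi$-orbit segment of time length $R$ meets $U^*$.  The union of the horocycle orbits through $Z_3$ has measure zero in $Y_3$.  So $V^*$ contains the fibre over a point $v$ whose horocycle orbit misses $Z_3$.  This orbit is dense, hence not periodic.  By Lemma \ref{l:model}(b) and continuity, there are a small closed disc $D_v\subset Y_3$ centred at $v$ and transverse to the flow, and a number $0<r'<\lambda r_1$, such that the disjoint union
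\[ Q=(D_v\times\T^k)\cup\overline{\Delta_{r'}} \]
satisfies $\phi_t(Q)\cap Q=\varnothing$ for $0<t\leq R+3$.  Shrink $D_v$ and choose $0<\eta<1$ so that the box $\{\phi_t(x):x\in D_v\times\T^k,\ |t|\leq\eta\}$ lies in $V^*$.  Its interior $V'$ is a window.  Now fix $\mu$ so small that $\beta'$ is supported in both $\Delta_{r'}$ and $\Delta_{r(V')}$.  Then $(\beta',V')$ is a good pair.

Let $q\in G(K)$, so $q\notin\overline{V'}$.  After moving $q$ slightly along its orbit, we may assume that $q\in Y\setminus(\overline{V'}\cup\overline{\Delta_{r'}})$.  Successive visits of a $\phi$-orbit to $Q$ are more than $R+3$ apart.  Therefore the maximal $\phi$-orbit segment through $q$ in $Y\setminus(\overline{V'}\cup\overline{\Delta_{r'}})$ has length greater than $R$.  It meets $U^*\subset G(U)$, and it is also an orbit segment in $Y_{\beta'}$.  This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:smooth}]
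Let $M=Y_\beta$.  Exhaust $M$ by compact sets $M_1\subset M_2\subset\cdots$.  Let $U_1,U_2,\ldots$ list the nonempty members of a countable basis for $M$, each one infinitely often.  We construct good pairs $(\beta^{(j)},V_j)$, diffeomorphisms $\Phi_j:M\to Y_{\beta^{(j)}}$, and compact sets $L_j\subset M$ with $\Phi_j(L_j)\cap\overline{V_j}=\varnothing$.  Writing $\mathscr F_j$ for the oriented foliation of $M$ by the preimages of the orbits under $\Phi_j$, we require for $j\geq 1$ that
\begin{enumerate}
\item  $L_{j-1}\cup M_j$ lies in the interior of $L_j$,
\item  $\mathscr F_j=\mathscr F_{j-1}$ on $L_{j-1}$,
\item  every point of $M_j$ is joined to $U_j$ by a segment of a leaf of $\mathscr F_j$ lying in $L_j$.
\end{enumerate}

Start with $L_0=\varnothing$, any window $V_0$, the regluing $\beta^{(0)}=\beta_\lambda$ for a small $\lambda$, and any $\Phi_0$.  Given stage $j-1$, apply Proposition \ref{p:step} with $K=\Phi_{j-1}(L_{j-1}\cup M_j)$ and $U=\Phi_{j-1}(U_j)$.  Let $(\beta^{(j)},V_j)$ be the new good pair and let $\Phi_j=G\Phi_{j-1}$.  Part (a) of the proposition gives (2).  By part (b) and continuity, each point of $L_{j-1}\cup M_j$ has a neighbourhood whose points are joined to $U_j$ by leaf segments within one compact set disjoint from $\Phi_j^{-1}(\overline{V_j})$.  Finitely many of these neighbourhoods cover $L_{j-1}\cup M_j$.  Let $L_j$ be the union of the corresponding compact sets.

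By (1) and (2), there is a smooth oriented foliation $\mathscr F$ of $M$ that equals $\mathscr F_j$ on $L_j$ for every $j$.  By (3), each leaf of $\mathscr F$ meets each basic open set.  The unit tangent field of $\mathscr F$ for a complete Riemannian metric generates a minimal flow.
\end{proof}

The next corollary includes Theorem \ref{t:main}(b).

\begin{corollary}  \label{c:sphere}
Let $n\geq 3$ and let $E\subset S^n$ be finite and nonempty.  Then $S^n\setminus E$ carries a smooth minimal vector field that extends smoothly by zero to $S^n$.
\end{corollary}

\begin{proof}
By Theorems \ref{t:euclidean} and \ref{t:smooth}, there is a smooth minimal flow on $\R^n=S^n\setminus\{\infty\}$.  The $\alpha$- and $\omega$-limit sets of an orbit are closed and invariant, so each is empty or all of $\R^n$.  They are not both empty, as the orbit is dense.  Hence each orbit passes from any nonempty open set to any other in forward time.  By Baire's theorem, the points with both half-orbits dense form a residual set.

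Each orbit is meagre, so we can pick $|E|-1$ such points on distinct orbits.  Deleting them leaves all orbits dense.  A diffeomorphism of $S^n$ takes these points and $\infty$ to $E$.  Finally, multiply the field by a positive smooth function on $S^n\setminus E$ that tends to zero at $E$ sufficiently fast, together with its derivatives.
\end{proof}

\section{Entire vector fields}
\label{sec:entire}

\noindent
To pass from smooth to entire fields, we use once more that orbits leave every compact set.  This lets us carry the error of an approximation out of the set along the flow.  Convergence of smooth maps below means locally uniform convergence of all derivatives.

\begin{lemma}  \label{l:stable}
Let $\xi$ be a smooth minimal vector field on $\R^n$, let $K$ be compact, and let $\xi_j\to\xi$ be smooth vector fields.  For all large $j$, the field $\xi_j$ agrees on $K$ with a smooth minimal vector field.
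\end{lemma}

\begin{proof}
Let $L$ be a closed ball with $K$ in its interior.  No forward orbit of $\xi$ stays in $L$, for its $\omega$-limit set would be a nonempty compact invariant set.  In particular, there are no zeros or periodic orbits.  So each point of $L$ has a neighbourhood $W$ that is relatively compact in the interior of an embedded flow box $D\times[0,T]$ whose exit $D\times\{T\}$ is disjoint from $L$.  Here $D$ is a closed transverse disc of dimension $n-1$.

Suppose that $\eta_j\to\xi$ and $\eta_j'\to\xi$, with $\eta_j=\eta_j'$ outside $W$.  For large $j$, flowing from $D\times\{0\}$ along $\eta_j$ and $\eta_j'$ defines embeddings $e_j$ and $e_j'$ of $D\times[0,T]$.  They converge to the given embedding and agree on a fixed neighbourhood of $(D\times\{0\})\cup(\partial D\times[0,T])$.  The map $e_j'e_j^{-1}$ takes $\eta_j$ to $\eta_j'$, tends to the identity, and equals the identity near the entrance and the sides of the box.  Interpolate between it and the identity with a fixed cutoff near the exit, away from $L$, and extend it by the identity.  This gives compactly supported diffeomorphisms $h_j\to\id$ with $(h_j)_*\eta_j=\eta_j'$ on $L$.

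Choose smooth functions $\chi_1,\ldots,\chi_q$, each supported in such a set $W$, with sum $1$ on $L$.  Apply the preceding paragraph to consecutive members of the list
\[ \xi+(\chi_1+\cdots+\chi_i)(\xi_j-\xi), \qquad i=0,\ldots,q, \]
and compose the $q$ resulting maps.  For large $j$, we get a diffeomorphism $h$ with $h_*\xi=\xi_j$ on $K$.  The field $h_*\xi$ is minimal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}(a)]
Let $B_R$ be the closed ball of radius $R$ about $0$ in $\R^n$, and let $\mathscr E$ be the space of entire vector fields on $\C^n$ that are real on $\R^n$.  If $w$ is a smooth compactly supported vector field on $\R^n$, then the fields
\[ w^{(s)}(z)=(s/\pi)^{n/2}\int_{\R^n}\exp\Big(-s\sum_{i=1}^n(z_i-x_i)^2\Big)\,w(x)\,dx \]
belong to $\mathscr E$ and converge to $w$ on $\R^n$, with all derivatives, as $s\to\infty$.  If $w=0$ on $B_R$, they also tend to $0$ uniformly on the complex ball $|z|\leq R/3$, because there $\operatorname{Re}\sum(z_i-x_i)^2\geq R^2/3$ for $|x|\geq R$.

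Let $U_1,U_2,\ldots$ list the nonempty members of a countable basis for $\R^n$, each one infinitely often.  We construct $\xi_j\in\mathscr E$, smooth minimal fields $\eta_j$, increasing radii $R_j\geq 3j$, and numbers $\epsilon_j>0$ such that for $j\geq 1$,
\begin{enumerate}
\item  $\xi_j=\eta_j$ on $B_{R_j}$,
\item  if $\xi\in\mathscr E$ and $|\xi-\xi_j|\leq\epsilon_j$ on $B_{R_j}$, then every real orbit of $\xi$ through $B_j$ meets $U_j$,
\item  $|\xi_{j+1}-\xi_j|<\epsilon_j/2$ on $B_{R_j}$ and on the complex ball $|z|\leq j$, and $\epsilon_{j+1}<\epsilon_j/2$.
\end{enumerate}

Suppose that stage $j$ is complete.  By compactness, there is $R_{j+1}\geq R_j+3$ such that every point of $B_{j+1}$ is joined to $U_{j+1}$ by an orbit segment of $\eta_j$ in the interior of $B_{R_{j+1}}$.  By compactness and Gronwall's inequality, all smooth fields that are uniformly close to $\eta_j$ on $B_{R_{j+1}}$ have the same property.  Let $\chi$ be a compactly supported smooth function equal to $1$ on $B_{R_{j+1}}$.  Put
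\[ w=\chi\,(\eta_j-\xi_j), \qquad \xi_{j+1}=\xi_j+w^{(s)}. \]
On $B_{R_{j+1}}$, the field $\xi_{j+1}$ equals $\eta_j+w^{(s)}-w$, which tends to $\eta_j$ as $s\to\infty$.  For large $s$, Lemma \ref{l:stable} provides $\eta_{j+1}$ as in (1), and (2) holds at stage $j+1$ with a small $\epsilon_{j+1}$.  Since $w=0$ on $B_{R_j}$, so does (3) for large $s$.  Stage $1$ is obtained in the same way from $\xi_0=0$, $R_0=0$, and a smooth minimal field $\eta_0$ given by Corollary \ref{c:sphere}, with (3) omitted.

By (3), the sequence $(\xi_j)$ converges to some $\xi\in\mathscr E$, and $|\xi-\xi_j|\leq\epsilon_j$ on $B_{R_j}$ for all $j$.  By (2), every orbit of $\xi$ in $\R^n$ is dense.  Choose an entire function $f$ on $\C$, real on $\R$, with $f(r^2)\geq\max_{B_r}|\xi|$ for all $r\geq 0$.  The field $e^{-f(z_1^2+\cdots+z_n^2)}\xi$ lies in $\mathscr E$ and has the same real orbits as $\xi$.  It is bounded on $\R^n$, hence complete there.
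\end{proof}

\section{Other classes of flows: Open problems}
\label{sec:open}

\noindent
Theorem \ref{t:smooth} applies to more manifolds than $\R^n$.  For example, replacing $\beta$ by $\beta\times\id$ gives a minimal flow on $\R^n\times\T^l$ for all $n\geq 3$ and $l\geq 0$.  It does not cover an arbitrary connected non-compact manifold of dimension at least three, and we do not know whether all of these carry minimal flows.

Our construction also leaves two questions about $\R^3$ unanswered.  The contractions of Lemma \ref{l:contract} do not preserve transverse area, so we obtain no invariant volume.  Is there a minimal vector field on $\R^3$ with zero divergence?  Furthermore, the proof of Theorem \ref{t:main}(a) gives no bound on the growth of the field in $\C^n$.  Is there a polynomial vector field on $\R^3$ all of whose orbits are dense?

\end{document}
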